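\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Open Problem}

\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}

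\title{An Adaptivity Dichotomy Theorem for Property Testing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Canonne and Gur showed that one extra round of adaptivity can make a property exponentially easier to test. For properties of dense graphs, on the other hand, symmetry allows all adaptivity to be removed at a quadratic cost. We ask what separates these two situations:
\begin{quote}\itshape
Under which symmetries does adaptivity help, and by how much?
\end{quote}
We answer this question for every class of transitive permutation groups. Exactly one of two things happens. If the groups have $q^{O(q)}$ orbits on $q$-tuples, then there is an integer $d$ such that every $q$-query tester for an invariant property can be made non-adaptive with $O(q^d)$ queries, and the exponent $d$ is optimal. Otherwise, for every $k\ge1$ there are invariant Boolean properties that can be tested with $q$ queries and $k$ rounds of adaptivity, but need $2^{q^{\Omega(1)}}$ queries with $k-1$ rounds. Thus the adaptivity hierarchy either collapses completely or is exponentially strict at every level.

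Along the way we prove a round hierarchy for every transitive group of order at most $2^{cn}$ on $n$ points. It gives exponential separations for affine-invariant properties, and separations with the optimal exponent, at every level, for dense graphs and hypergraphs.
\end{abstract}

\tableofcontents

\section{Introduction}

A property tester receives query access to a string $x\colon\Omega\to\Sigma$ and must tell whether $x$ has some property or is far from having it. The tester is \emph{$k$-adaptive} if it submits its queries in $k+1$ batches, each chosen after the earlier ones have been answered. Canonne and Gur~\cite{CG17} introduced this measure and proved a hierarchy theorem for it: for each $k$, some property is easy for $k$-adaptive testers and hard for $(k-1)$-adaptive ones.

Their general construction encodes a pointer-chasing problem, and so it relies on the positions of the input having names. The properties that one usually wants to test are instead invariant under a transitive group of relabellings, such as the permutations of the vertices of a graph or the affine maps of a vector space (see Sudan's survey~\cite{Sud10}). Such symmetry can destroy the advantage of adaptivity. Any $q$-query tester for a property of dense graphs can be replaced by one that reads a random induced subgraph on $2q$ vertices~\cite{AFKS00,GT03}, so no gap larger than quadratic can occur there. This leads to the following question.

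\begin{quote}\itshape
Which symmetries make adaptivity dispensable, and which leave room for a hierarchy?
\end{quote}

A priori, many behaviors are conceivable. The worst-case cost of removing adaptivity could be $q^{3/2}$ for one family of groups and quasi-polynomial for another. Or the first five rounds could be valuable and all later ones nearly useless. We show that none of this happens.

\subsection{Our Results}

Let $G$ be a transitive permutation group on a finite set $\Omega$, and let $o_G(q)$ be the number of orbits of $G$ on $\Omega^q$. This counts the essentially different sequences of $q$ queries. We call a class $\cG$ of such groups \emph{tame} if there is a constant $C$ with
\[
 o_G(q)\le q^{Cq}\qquad\text{for all }G\in\cG\text{ and all }q\ge2 .
\]
For instance, the symmetries of graphs form a tame class, while the affine groups over $\F_2$ do not. Our main result says that this count decides whether there is an exponential adaptivity hierarchy.

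\begin{theorem}[Adaptivity Dichotomy Theorem]\label{thm:main}
There is an absolute constant $\eps_0>0$ such that the following holds for every class $\cG$ of finite transitive permutation groups.
\begin{enumerate}[(i)]
\item Suppose that $\cG$ is tame. Then there is an integer $d\ge0$ such that, for every $G\in\cG$, every $q$-query $\eps$-tester for a $G$-invariant property, over any alphabet, can be replaced by a non-adaptive $\eps$-tester with $O(q^d)$ queries.

The exponent is optimal. If $d\ge1$, there is $\eps_1>0$ such that for every constant $k$ and all large $q$, some $G\in\cG$ has an invariant property that is $\eps$-testable with $q/\eps^2$ queries for all $\eps$, whereas every $k$-adaptive $\eps_1$-tester makes $\Omega((q/\log q)^d)$ queries.
\item Suppose that $\cG$ is not tame. Then for every $k\ge1$ and infinitely many $q$, some $G\in\cG$ has an invariant \emph{Boolean} property that has a $k$-adaptive $\eps$-tester with $q/\eps^2$ queries for all $\eps$, whereas every $(k-1)$-adaptive $\eps_0$-tester makes at least $2^{q^{1/5}}$ queries.
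\end{enumerate}
\end{theorem}

The integer $d$ has a structural description (Definition~\ref{def:dim}). It is $1$ for fully symmetric properties, $2$ for graphs, and $d$ for $d$-uniform hypergraphs. In every tame class the non-adaptive tester simply reads a random translate of one fixed set. So canonical testers in the style of Goldreich and Trevisan are the only reason for a transitive symmetry to rule out exponential gaps.

Canonne and Gur also asked how cheaply the number of rounds can be reduced in general. For invariant properties, Theorem~\ref{thm:main} gives an all-or-nothing answer.

\begin{corollary}[Downward collapse]
Suppose that for one value of $k\ge1$, all $k$-adaptive $q$-query testers for $\cG$-invariant Boolean properties can be made $(k-1)$-adaptive with $2^{q^{o(1)}}$ queries. Then all testers for $\cG$-invariant properties, over all alphabets, can be made non-adaptive with polynomial overhead.
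\end{corollary}

Our second theorem gives quantitative bounds for each individual group that is not too large.

\begin{theorem}\label{thm:small}
There are absolute constants $c,\eps_0>0$ such that the following holds for all large $n$. For every transitive group $G$ on $n$ points with $\log|G|\le cn$ and every $1\le k\le n^{1/4}$, there is a $G$-invariant Boolean property such that
\begin{enumerate}[(i)]
\item it has a $k$-adaptive $\eps$-tester with $O\big((\log|G|+k^2\log(2k)\log^3n)/\eps^2\big)$ queries; yet
\item every $(k-1)$-adaptive $\eps_0$-tester for it makes $\Omega\big(n/(k\log^2n)\big)$ queries.
\end{enumerate}
\end{theorem}

Take $k$ and $\eps$ to be constants. For affine-invariant properties of functions $\F_2^m\to\{0,1\}$, the separation is $O(m^3)$ versus $\Omega(2^m/m^2)$. For properties of $d$-uniform hypergraphs on $v$ vertices, with $d\geq 2$, it is $O(v\log v)$ versus $\Omega(v^d/\log^2v)$. In particular, in the dense graph model \emph{any single round} can account for the whole quadratic gap, up to logarithmic factors.

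The properties that witness our lower bounds are constructed for the purpose, and their testers have two-sided error. The property in Theorem~\ref{thm:main}(i) is over an alphabet of size $2^{O(\log^2q)}$. We leave two questions open.

\begin{problem}
For a tame class, what is the optimal exponent when only Boolean properties are allowed?
\end{problem}
\begin{problem}
Can the bound $2^{q^{1/5}}$ in Theorem~\ref{thm:main}(ii) always be raised to $2^{\Omega(q)}$?
\end{problem}

\subsection{Previous Work}

Besides their general hierarchy, Canonne and Gur~\cite{CG17} proved one for cycle-freeness in bounded-degree graphs, a model in which adaptivity was already known to be essential~\cite{RS06}. Rounds in that model remain an active topic~\cite{FR26}. Relabelling a bounded-degree graph changes the answers as well as the positions, so that model lies outside our framework.

Adaptivity is known to be dispensable in several particular settings. These include dense graphs~\cite{AFKS00,GT03}, index-invariant properties in the huge object model~\cite{CFGMS22} and, for a reason unrelated to permutation symmetry, linear properties~\cite{BHR05}. Our Lemma~\ref{lem:sim} is the argument of~\cite{GT03}, stated for a general group. For dense graphs, polynomial gaps were shown in~\cite{GR11}, and Goldreich and Wigderson~\cite{GW21} proved that the quadratic bound is nearly tight, even with one-sided error. They compare adaptive with non-adaptive testers, by transporting properties of strings to graphs whose vertex order can be recovered locally. Lemma~\ref{lem:atlas} uses the same idea of recovering the hidden relabelling, for an arbitrary group and without spending a round on it. Pointer chasing as a source of round hierarchies goes back to~\cite{PS82,NW93}, and we combine it with secret sharing~\cite{Sha79}.

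\paragraph{Symmetry in other settings.}
The closest classification that we know of is due to Ben-David, Childs, Gily\'en, Kretschmer, Podder and Wang~\cite{BCG20}. They determine which \emph{primitive} groups allow superpolynomial quantum speedups for partial functions. For general groups they show that a small primitive factor, or an unbounded number of factors, allows such a speedup. We borrow this division into cases. Our main additional task on the group-theoretic side is to handle every way in which boundedly many large factors can be glued together. The sets that we construct for this purpose are quantitative analogues of the envelopes used in model theory~\cite{CHL85,CH03}, although we invoke no result from that theory.

\subsection*{Organization}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:def} defines the dimension of a class. Section~\ref{sec:dich} derives both theorems from six lemmas, and proves the three of them that concern groups and simulation. Section~\ref{sec:hier} proves the other three, which are lower bounds. Section~\ref{sec:misc} contains some examples.

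\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$. We write $n=|\Omega|$ and use $\dist$ for relative Hamming distance. A property $\cP\subseteq\Sigma^\Omega$ is \emph{$G$-invariant} if $x\in\cP$ implies $x\circ g\in\cP$ for all $g\in G$. An algorithm is $G$-invariant if it accepts $x$ and $x\circ g$ with the same probability. An \emph{$\eps$-tester} accepts each $x\in\cP$, and rejects each $x$ with $\dist(x,\cP)>\eps$, with probability at least $2/3$. Algorithms are non-uniform, and only their queries are counted.

The \emph{advantage} of an algorithm on two input distributions is the absolute difference of its acceptance probabilities. We use the following standard principle several times. If two experiments give the same probability to each outcome outside some bad event, then the bad event is equally likely in both, and its probability bounds their statistical distance.

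\paragraph{Trees.}
Our trees are finite and rooted. All leaves have the same depth, and nodes of equal depth have equally many children. A \emph{level} consists of the non-leaf nodes of one depth. A \emph{subtree} is a nonempty set of nodes closed under taking ancestors. We write $[v,w,\dots]$ for the smallest subtree containing $v,w,\dots$, and $G_T$ for the pointwise stabilizer of $T$.

\paragraph{Codes.}
The next fact follows from the Gilbert--Varshamov bound, by appending to each codeword its complement.

\begin{fact}\label{fact:code}
There is a constant $C$ such that, for every set $\Lambda$ with $|\Lambda|\ge2$ and every even $s\ge C\log|\Lambda|$, there is a code $\Lambda\to\{0,1\}^s$ with minimum distance at least $s/4$ whose codewords all have weight $s/2$.
\end{fact}

\paragraph{Groups.}
A \emph{Cameron group} with parameters $(m,j,r)$, where $1\le j\le m/2$, is a group $P$ with $(A_m)^r\le P\le S_m\wr S_r$, acting on the subsets of $[r]\times[m]$ that have $j$ elements in each of the $r$ rows. Its \emph{arity} is $rj$. We use one consequence of the classification of finite simple groups, which sharpens a theorem of Cameron.

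\begin{theorem}[{Mar\'oti~\cite[Theorem 1.1]{Mar02}}]\label{thm:maroti}
A primitive group of degree $N\geq 2$ is a Cameron group, or is one of $M_{11},M_{12},M_{23},M_{24}$ in its $4$-transitive action, or has order at most $N^{1+\log N}$.
\end{theorem}

Recall that if $|Y|\ge5$, then $\Alt(Y)$ has no proper subgroup of index less than $|Y|$. Suppose that a group $K$ acts on sets $Y,Y'$ of size at least $7$, inducing at least the alternating group on each. We call $Y$ and $Y'$ \emph{linked} if there is a $K$-equivariant bijection between them. This bijection is unique, since $\Alt(Y)$ has trivial centralizer in $\Sym(Y)$.

\begin{fact}\label{fact:scott}
If $Y_1,\dots,Y_p$ are such sets and no two are linked, then the image of $K$ in $\prod_i\Sym(Y_i)$ contains $\prod_i\Alt(Y_i)$.
\end{fact}
\begin{proof}
The commutator subgroup $K'$ induces exactly $\Alt(Y_i)$ on each $Y_i$. By Scott's lemma~\cite{Sco80}, a subdirect product of nonabelian finite simple groups is a direct product of diagonal subgroups. So if $K'$ does not induce the whole product, then it acts on some pair $Y_i,Y_j$ through the graph of an isomorphism $\Alt(Y_i)\to\Alt(Y_j)$. As the degree is at least $7$, this isomorphism comes from a bijection $\beta$, which is the unique $K'$-equivariant one. For $g\in K$, the bijection $g\beta g^{-1}$ is also $K'$-equivariant, so it equals $\beta$. Hence $Y_i$ and $Y_j$ are linked.
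\end{proof}

\section{The Dimension of a Class of Groups}\label{sec:def}

We begin with the definition that determines the exponent in Theorem~\ref{thm:main}.

\begin{definition}[Dimension]\label{def:dim}
Let $G$ be transitive on $\Omega$. A \emph{$(d,B)$-tree} for $G$ is a tree of depth at most $B$ on which $G$ acts by automorphisms, transitively on the leaves, such that the following hold.
\begin{enumerate}[(i)]
\item There is a $G$-equivariant map $\pi$ from the leaves to $\Omega$ that is at most $B$-to-one.
\item Each level is \emph{small}, meaning that its nodes have at most $B$ children, or \emph{large}, meaning that its nodes $v$ have more than $B$ children and $G_v$ induces at least the alternating group on them.
\item At most $d$ levels are large.
\end{enumerate}
The \emph{dimension} of $\cG$ is the least $d$ for which there is a $B$ such that every $G\in\cG$ has a $(d,B)$-tree. If there is no such $d$, the dimension is infinite.
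\end{definition}

By transitivity, $\pi$ maps a uniformly random leaf to a uniformly random point. The next two notions capture, respectively, a reason for adaptivity to be useless and a reason for it to be useful.

\begin{definition}[Universal sets]
A set $U\subseteq\Omega$ is \emph{$q$-universal} if for all $0\le j<q$, all $u_1,\dots,u_j\in U$ and all $\omega\in\Omega$, some $g\in G$ fixes $u_1,\dots,u_j$ and maps $\omega$ into $U$.
\end{definition}

\begin{definition}[Atlases]
An \emph{atlas} for $G$ of \emph{size} $N$ and \emph{cost} $\rho$ consists of a labelling $\lambda\colon\Omega\to[N]$, a finite set $D$, a family $\cM$ of at most $2^\rho$ maps $D\to[N]$, and a random map $\varphi\colon D\to\Omega$, such that
\begin{enumerate}[(i)]
\item each $\mu\in\cM$ takes every value in $[N]$ equally often;
\item $g\circ\varphi$ has the same distribution as $\varphi$, for every $g\in G$; and
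\item $\Pr[\lambda\circ\varphi\in\cM]\ge1-1/N$.
\end{enumerate}
\end{definition}

Informally, an atlas lets an invariant algorithm address $N$ memory locations once it has learned $\rho$ bits. Every $G$ has the \emph{trivial atlas}, of size $n$ and cost $\log|G|$: take $D=\Omega$, $\lambda=\mathrm{id}$, $\cM=G$, and $\varphi$ uniform in $G$.

\section{The Dichotomy}\label{sec:dich}

\subsection{High-Level Overview}

The proof has three parts. First, finite dimension gives small universal sets, and these remove adaptivity.

\begin{lemma}\label{lem:sim}
Let $U$ be $q$-universal. Then $o_G(q)\le|U|^q$, and every $q$-query $\eps$-tester for a $G$-invariant property can be replaced by a non-adaptive $\eps$-tester with $|U|$ queries. The replacement preserves one-sided error.
\end{lemma}

\begin{lemma}\label{lem:univ}
If $G$ has a $(d,B)$-tree, then for every $q\geq1$ it has a $q$-universal set of size $O_{d,B}(q^d)$.
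\end{lemma}

Second, infinite dimension can arise in only two ways.

\begin{lemma}\label{lem:class}
If $\cG$ has infinite dimension, then it is not tame, and at least one of the following holds.
\begin{enumerate}[(a)]
\item For all $L$ and $m$, some $G\in\cG$ preserves a tree of depth $L$ with leaf set $\Omega$, in which every non-leaf node has at least $m$ children.
\item For infinitely many $N$, some $G\in\cG$ has an atlas of size $N$ and cost $O(\log^2N)$.
\end{enumerate}
\end{lemma}

Third, each of these structures can carry a pointer-chasing problem. Below, $c$ and $\eps_0$ are positive absolute constants, and the upper bounds hold for all $\eps\in(0,1]$.

\begin{lemma}\label{lem:atlas}
Let $N$ be large and $1\le k\le N^{1/4}$. If $G$ has an atlas of size $N$ and cost $\rho\le cN$, then some $G$-invariant Boolean property has a $k$-adaptive $\eps$-tester with $O((\rho+k^2\log(2k)\log^3N)/\eps^2)$ queries, while its $(k-1)$-adaptive $\eps_0$-testers need $\Omega(N/(k\log^2N))$ queries.
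\end{lemma}

\begin{lemma}\label{lem:deep}
For every $k\ge1$ and all large $N$ there are $L$ and $m$ such that the following holds. If $G$ preserves a tree as in Lemma~\ref{lem:class}(a), then some $G$-invariant Boolean property has a $k$-adaptive $\eps$-tester with $O_k(\log^4N/\eps^2)$ queries, while its $(k-1)$-adaptive $\eps_0$-testers need at least $N^{1/(2k)}$ queries.
\end{lemma}

\begin{lemma}\label{lem:exp}
For all $d\ge1$ and $B$ there is $\eps_1>0$ such that the following holds for every constant $k$ and all large $h$. Suppose that $G$ has a $(d,B)$-tree with exactly $d$ large levels, on each of which the nodes have at least $h$ children. Then some $G$-invariant property, over an alphabet of size $2^{O(\log^2h)}$, has an $\eps$-tester with $O(h\log h/\eps^2)$ queries, while its $k$-adaptive $\eps_1$-testers need $\Omega(h^d)$ queries.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:small}]
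Suppose that $\cG$ has finite dimension $d$, witnessed by $B$. By Lemmas~\ref{lem:sim} and~\ref{lem:univ}, the class is tame and the $O(q^d)$ simulation holds. Let $d\ge1$. For every $h$, some $G\in\cG$ satisfies the hypothesis of Lemma~\ref{lem:exp}, since otherwise every group in $\cG$ would have a $(d-1,\max(B,h))$-tree. Taking $h=\Theta(q/\log q)$ proves optimality.

Suppose that $\cG$ has infinite dimension. By Lemma~\ref{lem:class} it is not tame, and Lemma~\ref{lem:atlas} or Lemma~\ref{lem:deep} applies for infinitely many $N$. In either case we may take $q=\Theta_k(\log^4N)$, and the lower bound $N^{\Omega(1/k)}$ exceeds $2^{q^{1/5}}$ for large $N$. In particular, tameness is equivalent to finite dimension, and Theorem~\ref{thm:main} follows.

Theorem~\ref{thm:small} is Lemma~\ref{lem:atlas} for the trivial atlas.
\end{proof}

\subsection{Finite Dimension: Removing Adaptivity}

\begin{proof}[Proof of Lemma~\ref{lem:sim}]
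Given $\omega_1,\dots,\omega_q\in\Omega$, define $h_0=\mathrm{id}$ and $h_j=s_jh_{j-1}$, where $s_j\in G$ fixes $h_{j-1}\omega_1,\dots,h_{j-1}\omega_{j-1}$ and maps $h_{j-1}\omega_j$ into $U$. We choose $s_j$ by a fixed rule that depends only on $\omega_1,\dots,\omega_j$. Then $h_q\omega_j=h_j\omega_j\in U$ for all $j$. So every orbit on $\Omega^q$ meets $U^q$.

Let $A$ be a tester, padded to make exactly $q$ queries. The new tester picks a uniform $g\in G$ and reads $x$ on $gU$. It then runs $A$, answering the $j$th query $\omega_j$ by $x(gh_j\omega_j)$.

Fix $x$ and the coins of $A$. The simulated run is the run of $A$ on $x\circ g'$, where $g'=gh_q$. The map $g\mapsto g'$ is injective: $g'$ determines that run, hence $\omega_1,\dots,\omega_q$, hence $h_q$, and hence $g$. So $g'$ is uniform in $G$. The new tester therefore accepts $x$ with the probability that $A$ accepts a random translate of $x$. Translation preserves both membership in the property and distance from it.
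\end{proof}

To build a universal set we would like to keep $O(q)$ children of each node on a large level. These choices cannot be made independently, because fixing one node may fix children of far-away nodes. The next lemma shows that all such dependencies are described by a single equivalence relation. We write $m_v$ for the number of children of $v$.

\begin{lemma}[Atoms]\label{lem:atoms}
Let $G$ act on a tree of depth $L$, and let $\theta\ge\max(7,3L+1)$. Suppose that each non-leaf node $v$ is either \emph{narrow}, with $m_v\le\theta$, or \emph{wide}, with $m_v>3\theta$ and $G_v$ inducing at least the alternating group on its children. Then the children of wide nodes can be partitioned into classes, called \emph{atoms}, so that:
\begin{enumerate}[(i)]
\item an atom contains neither two siblings, nor a node and one of its proper ancestors;
\item if an atom contains a child of $v$ and a child of $w$, then $|m_v-m_w|\le\theta$;
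\item if $T$ is a subtree with $|T|\le\theta$ and $v\in T$ is wide, then the children of $v$ whose atoms are disjoint from $T$ form a single $G_T$-orbit.
\end{enumerate}
\end{lemma}

\begin{proof}
All subtrees in this proof have at most $\theta$ nodes. For a wide node $v\in T$, let $Y_v(T)$ be the set of children of $v$ that are moved by $G_T$.

\paragraph{Step 1: adding one node.} We claim that for all $T$ and all wide $v\in T$,
\begin{equation}\label{eq:inv}
|Y_v(T)|\ge m_v-|T|>2\theta,\qquad\text{and $G_T$ induces at least $\Alt(Y_v(T))$.}
\end{equation}
Suppose that \eqref{eq:inv} holds for all wide nodes of $T$. Let $T^+=T\cup\{y\}$, where $y\notin T$ is a child of $u\in T$. Among the sets $Y_v(T)$, choose one representative from each class of linked sets, and call these $Y^1,\dots,Y^p$. By Fact~\ref{fact:scott}, $G_T$ induces at least $\prod_i\Alt(Y^i)$. There are two cases.
\begin{itemize}
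\item \emph{The node $u$ is narrow, or $G_T$ fixes $y$.} Then $G_{T^+}$ has index at most $\theta<|Y^i|$ in $G_T$. Its image meets each factor $\Alt(Y^i)$ in a subgroup of index at most $\theta$, and so contains that factor. No set $Y_v$ with $v\in T$ changes.
\item \emph{The node $u$ is wide and $y\in Y_u(T)$.} We may take $Y^1=Y_u(T)$. Then $G_{T^+}$ induces at least $\Alt(Y^1\setminus\{y\})\times\prod_{i>1}\Alt(Y^i)$. Each $Y_v(T)$ that is linked to $Y_u(T)$ loses exactly the element that corresponds to $y$, and the other sets do not change.
\end{itemize}
In both cases, \eqref{eq:inv} holds for $T^+$ and all wide $v\in T$, and \emph{unlinked sets remain unlinked}.

Now \eqref{eq:inv} follows by induction on $|T|$. If $T=[v]$, it is the definition of a wide node. Otherwise, remove a deepest node of $T\setminus[v]$ and apply the analysis above.

\paragraph{Step 2: the relation.} Let $z$ and $z'$ be children of wide nodes $v$ and $w$. Write $z\approx z'$ if $Y_v([v,w])$ and $Y_w([v,w])$ contain $z$ and $z'$, respectively, and are linked by a bijection that takes $z$ to $z'$. This relation is reflexive and symmetric. We record two observations.

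\begin{enumerate}[(A)]
\item \emph{Let $T\supseteq[v,w]$, $z\in Y_v(T)$ and $z'\in Y_w(T)$. Then $z\approx z'$ if and only if $Y_v(T)$ and $Y_w(T)$ are linked by a bijection that takes $z$ to $z'$.}

Indeed, a linking bijection for $[v,w]$ is $G_T$-equivariant, so it restricts to the unique linking bijection for $T$. If there is none for $[v,w]$, then by Step~1 there is none for $T$.

\item \emph{Let $z$ be a child of a wide node $v\in T$. Then $G_T$ fixes $z$ if and only if $z\approx y$ for some $y\in T$.}

If $z\approx y\in T$, then $G_T$ fixes $y$, and so it fixes $z$ by equivariance. Conversely, suppose that $G_T$ fixes $z$, and grow $T$ from $[v]$ one node at a time. At some point $z$ leaves $Y_v$. By Step~1, it then corresponds under a linking bijection to the node $y$ being added. So $z\approx y$ by (A).
\end{enumerate}

\paragraph{Step 3: transitivity.} Let $z\approx z'\approx z''$, with parents $u,v,w$. Put $T=[u,v]\cup[v,w]$, which has at most $3L+1$ nodes. Both $G_{[u,v]}$ and $G_{[v,w]}$ move $z'$. By (B), $z'$ is not related to any node of these two subtrees, and so, by (B) again, $G_T$ moves $z'$. By equivariance it also moves $z$ and $z''$. By (A), there are linking bijections for $T$ that take $z$ to $z'$ and $z'$ to $z''$. Composing them and using (A) once more gives $z\approx z''$.

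Let the atoms be the classes of $\approx$. The bijection linking $Y_v([v])$ to itself is the identity, so distinct siblings are inequivalent. Applying (B) with $T=[v]$ gives the rest of (i). Linked sets have equal size, so \eqref{eq:inv} gives (ii). Finally, (B) and \eqref{eq:inv} give (iii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:univ}]
Let $L\le B$ be the depth of the tree, and put $\theta_0=C_0q$ for a sufficiently large constant $C_0=C_0(d,B)$. One of the $L+1$ intervals $(3^j\theta_0,3^{j+1}\theta_0]$, for $0\le j\le L$, contains none of the numbers $m_v$. Let $\theta$ be its left endpoint. Then $\theta=O(q)$ and $\theta\ge\max(B,7,3L+1,qL+1)$, so Lemma~\ref{lem:atoms} applies.

For each atom $\alpha$, choose a member and let $m(\alpha)$ be the number of children of that member's parent. \emph{Keep} $\alpha$ with probability $3\theta/m(\alpha)$, independently for different atoms. Let $W$ be the subtree of all nodes $v$ such that every atom meeting $[v]$ is kept.

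A narrow node of $W$ has all its children in $W$. Condition on a wide node $v$ lying in $W$. By (i), its children lie in $W$ independently, and by (ii) their expected number is between $2\theta$ and $5\theta$. By the Chernoff bound, there are more than $\theta$ of them except with probability $e^{-\theta/4}$. It follows that
\[
 \E|W|\le S:=(B+1)B^B(5\theta)^d ,
\]
and that the expected number of wide nodes in $W$ with at most $\theta$ children in $W$ is at most $Se^{-\theta/4}<1/2$. So we can fix an outcome in which $|W|\le2S$ and there is no such node. Let $U$ be the image under $\pi$ of the leaves of the tree that lie in $W$.

Take $u_1,\dots,u_j\in U$ with $j<q$, and $\omega\in\Omega$. Lift the $u_i$ to leaves $\ell_i\in W$, and lift $\omega$ to any leaf $\ell$. If $\ell\notin W$, let $v$ be its deepest ancestor in $W$, and let $z$ be the child of $v$ in the direction of $\ell$. Then $v$ is wide and the atom of $z$ is not kept. Put $T=[\ell_1,\dots,\ell_j,v]$, so that $T\subseteq W$ and $|T|\le qL+1\le\theta$.

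The atom of $z$ is disjoint from $T$, because it is not kept. The node $v$ has more than $|T|$ children in $W$, and they lie in distinct atoms. So one of them, say $z'$, also has an atom disjoint from $T$. By (iii), an element of $G_T$ maps $z$ to $z'$. This element fixes every $\ell_i$, and it takes $\ell$ to a leaf with a deeper ancestor in $W$. Repeating at most $L$ times moves $\ell$ into $W$. Since $\pi$ is equivariant, $U$ is $q$-universal.
\end{proof}

\subsection{Infinite Dimension: Where the Hierarchy Comes From}

\begin{proof}[Proof of Lemma~\ref{lem:class}]
For each $G\in\cG$, fix a point $\omega$ and an unrefinable chain $G=K_0>K_1>\dots>K_L=G_\omega$. The blocks $K_i\omega$ and their translates form a $G$-invariant tree with leaf set $\Omega$. The $i$th \emph{layer} is the primitive group $P$ that $K_{i-1}$ induces on the set $X$ of sub-blocks of $\Delta=K_{i-1}\omega$. Fix a map $\iota\colon X\to\Delta$ that picks a point from each sub-block.

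Layers pass two features to $G$. First, $o_G(q)\ge o_P(q)$, since an element of $G$ that maps one tuple from $\iota(X)$ to another must stabilize $\Delta$.

Second, an atlas $(\lambda_0,D,\cM,\varphi_0)$ for $P$ gives an atlas for $G$ of the same size and cost. For each translate $\Delta'$ of $\Delta$, choose $t_{\Delta'}\in G$ mapping $\Delta$ to $\Delta'$. Label $\omega'\in\Delta'$ by the $\lambda_0$-label of the sub-block containing $t_{\Delta'}^{-1}\omega'$, and call this labelling $\lambda$. Put $\varphi=g\circ\iota\circ\varphi_0$ for an independent uniform $g\in G$. Then $\lambda\circ\varphi=\lambda_0\circ(t_{g\Delta}^{-1}g)\circ\varphi_0$, where $t_{g\Delta}^{-1}g\in K_{i-1}$. This has the same distribution as $\lambda_0\circ\varphi_0$.

We now consider four cases, which are exhaustive.

\paragraph{Case 1: the length $L$ is unbounded.}
Merging consecutive levels of the tree gives (a). Pairs of leaves whose lowest common ancestors have different depths lie in different orbits. So $o_G(2)$ is unbounded, and $\cG$ is not tame.

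\paragraph{Case 2: there are non-Cameron layers of unbounded degree $N$.}
By Theorem~\ref{thm:maroti}, such a layer has $|P|\le N^{1+\log N}$ once $N>24$. Its trivial atlas gives (b). For $q=2\lceil1+\log N\rceil$ we have $o_P(q)\ge N^q/|P|\ge N^{q/2}$. This is not bounded by $q^{O(q)}$, so $\cG$ is not tame.

\paragraph{Case 3: there are Cameron layers of unbounded arity $u=rj$.}
Two points of such a layer are sets whose intersection can have any size from $0$ to $u$. So $o_P(2)>u$, and $\cG$ is not tame.

To build an atlas, put $s=\lfloor u/2\rfloor$, $N=2^s$ and $D=\F_2^u$. Choose uniformly a list of $u$ disjoint ordered pairs $(e_i^0,e_i^1)$ in $[r]\times[m]$, each contained in a row, with $j$ pairs in each row. Let $\varphi_0(z)=\{e_i^{z_i}:i\in[u]\}$. The distribution of $\varphi_0$ is $P$-invariant.

For a coloring $\chi\colon[r]\times[m]\to\F_2^s$, let $\lambda_0(S)=\sum_{e\in S}\chi(e)$. If $\chi$ is uniformly random, then $\lambda_0\circ\varphi_0$ is a uniformly random affine map $\F_2^u\to\F_2^s$. It fails to be onto with probability at most $2^{s-u}\le1/N$. Fix a coloring for which this bound holds over the choice of $\varphi_0$, and let $\cM$ consist of the surjective affine maps. The cost is $s(u+1)=O(\log^2N)$, which gives (b).

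\paragraph{Case 4: none of the above.}
Then there is a $C$ such that always $L\le C$, and every layer has degree at most $C$ or is a Cameron group of arity at most $C$. We show that the dimension is finite, so this case does not occur. Here ``bounded'' means bounded in terms of $C$.

We build a descending chain of subgroups of bounded length, starting from $G$. In each step, either the index is bounded, or the action on the cosets is that of an alternating or symmetric group on its natural domain. After $i$ stages, the chain will end in a subgroup of $K_i$ of bounded index.

Suppose that it currently ends in $H\le K_{i-1}$, of index $b$. Note that $[K_i:H\cap K_i]\le b$. If the $i$th layer has degree at most $C$, or is a Cameron group with $m\le b+C+5$, then its degree is bounded, and we append $H\cap K_i$.

Otherwise, the image of $H$ in the layer has index less than $m$, so it contains $(A_m)^r$. Append the subgroup of $H$ that preserves each row, which has index at most $r!$. The sub-block $K_i\omega$ corresponds to a set of $rj$ elements of $[r]\times[m]$. Stabilize these elements one at a time, appending each stabilizer. At each of these steps, the current group induces at least the alternating group on the remaining elements of the relevant row. The last subgroup lies in $H\cap K_i$, with index at most $(rj)!$. This completes the stage.

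The cosets of the subgroups in the final chain form a tree on which $G$ acts, and its leaves map boundedly-to-one onto $G/G_\omega=\Omega$. This is a $(B,B)$-tree for a bounded $B$.
\end{proof}

\section{Adaptivity Hierarchies under Symmetry}\label{sec:hier}

We first develop two tools, and then prove Lemmas~\ref{lem:atlas}--\ref{lem:exp}.

\subsection{From Robust Problems to Testable Properties}

To turn a query problem into a testing problem, \cite{CG17} encodes the input with a locally testable and (relaxed) locally decodable code. We have no such codes with a prescribed symmetry group. The next lemma makes local testability unnecessary. It defines the property by a threshold on a score that is easy to estimate and that can always be raised, when below the threshold, by changing one symbol.

Fix a symbol $\star\in\Sigma$, and let $\wt(x)$ be the fraction of positions where $x$ equals $\star$.

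\begin{lemma}[Transference]\label{lem:transfer}
Let $\delta\in(0,1)$, $w\in[0,1/2]$ and $\gamma=\delta/2000$. Let $A$ be a $G$-invariant $r$-adaptive algorithm with $q$ queries, and let $a(y)$ be the probability that it accepts $y$. For $b\in\{0,1\}$, call $x$ \emph{$b$-good} if $|\wt(x)-w|\le\gamma$ and $|a(y)-b|\le0.1$ for all $y$ with $\dist(x,y)\le\delta$.

Suppose that $x\sim\cD_b$ is $b$-good with probability at least $0.9$, and that every $(k-1)$-adaptive algorithm with at most $Q$ queries has advantage at most $0.1$ on $\cD_0,\cD_1$. Then some $G$-invariant property $\cP\subseteq\Sigma^\Omega$ has an $r$-adaptive $\eps$-tester with $O((q+\delta^{-2})/\eps^2)$ queries for all $\eps$, while every $(k-1)$-adaptive $\gamma$-tester for $\cP$ makes more than $Q$ queries.
\end{lemma}

\begin{proof}
Let $T_tx$ be obtained from $x$ by replacing each symbol with $\star$, independently, with probability $1-e^{-t}$. With $\tau=\delta/20$, define
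\[
 F(x)=\frac1\tau\int_0^\tau\E\,a(T_tx)\,dt,\qquad
 \Phi(x)=F(x)+\frac{10}{\tau}\big(\wt(x)-w\big),\qquad
 \cP=\{x:\Phi(x)\ge1/2\}.
\]
The property $\cP$ is $G$-invariant.

\paragraph{The tester.}
Let $x^\omega$ be $x$ with the symbol at $\omega$ replaced by $\star$. The operator $\cL f(x)=\sum_\omega(f(x^\omega)-f(x))$ generates the semigroup $f\mapsto\E f(T_t\,\cdot)$. Hence
\[
 \cL F(x)=\frac{\E\,a(T_\tau x)-a(x)}{\tau}\ge-\frac1\tau,
 \qquad \cL\wt(x)=1-\wt(x).
\]
If $x\notin\cP$, then $\wt(x)<w+\tau/20<0.6$, and so $\cL\Phi(x)\ge3/\tau\ge1$. Thus some single replacement raises $\Phi$ by at least $1/n$. Iterating, we get
\[
 n\cdot\dist(x,\cP)\le\lceil n(1/2-\Phi(x))\rceil\qquad\text{for all }x\notin\cP .
\]
If $\eps<1/n$, the tester reads the whole input. Otherwise, $\dist(x,\cP)>\eps$ implies that $j=n\cdot\dist(x,\cP)$ is at least $2$, and therefore $1/2-\Phi(x)>(j-1)/n>\eps/2$. So it suffices to estimate $\Phi(x)$ to within $\eps/4$. This takes $O(1/\eps^2)$ parallel runs of $A$ on noisy copies of $x$, together with $O(1/(\tau\eps)^2)$ uniform queries.

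\paragraph{The lower bound.}
Let $x$ be $b$-good and let $\dist(x,y)\le\gamma$. For $t\le\tau$, Markov's inequality gives $\dist(T_ty,y)\le\delta/2$ with probability at least $0.9$. So $|F(y)-b|\le0.2$.

Note that $10\gamma/\tau=0.1$. If $b=1$, then $\Phi(x)\ge0.7$, so $x\in\cP$. If $b=0$, then $\Phi(y)\le0.4$ for all such $y$, so $\dist(x,\cP)>\gamma$. A $\gamma$-tester therefore accepts $\cD_1$ with probability at least $0.6$ and $\cD_0$ with probability at most $0.4$. Its advantage is at least $0.2$.
\end{proof}

For Boolean properties we always take $\delta=10^{-10}$ and $w=1/2$, and we put $\eps_0=\delta/2000$.

\subsection{Chasing Secret Keys}

Let $\cK\supseteq\{0,1\}$ be a finite set of \emph{keys}. A \emph{scheme} assigns to each key $\kappa$ and each \emph{secret} $\sigma\in\cK$ a distribution $\nu(\kappa,\sigma)$ on tables indexed by a fixed set of \emph{cells}. A set of cells is \emph{$\kappa$-safe} if the marginal of $\nu(\kappa,\sigma)$ on it does not depend on $\sigma$.

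The \emph{$k$-step chain} $\cE_b$ is the following distribution. Draw independent uniform keys $\kappa_1,\dots,\kappa_k$, and set $\kappa_{k+1}=b$. Then draw independent tables $f_i\sim\nu(\kappa_i,\kappa_{i+1})$ for $i\in[k]$. A query to a cell returns its entry in $f=(f_1,\dots,f_k)$. A \emph{$Q$-attacker} makes at most $Q$ queries to $f$ in $k$ batches, and is told $\kappa_1$ after it has chosen its first batch.

\begin{lemma}\label{lem:chain}
Let $\kappa$ be a uniform hidden key. Suppose that for every algorithm that makes $Q$ queries in $k$ batches to a table drawn from $\nu(\kappa,0)$, the queried set is $\kappa$-safe with probability at least $1-p$. Then every $Q$-attacker has advantage at most $kp$ on $\cE_0,\cE_1$.
\end{lemma}

\begin{proof}
We may assume that the attacker is deterministic. Let $\cH_i$ be $\cE_1$, modified by drawing $f_j$ from $\nu(\kappa_j,0)$ for all $j>i$. Thus $\cH_k=\cE_1$ and $\cH_{k-1}=\cE_0$. Let $Q_i$ be the set of cells queried in the first $i$ batches, and let
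\[
 u_i=\Pr_{\cH_{i-1}}[\,Q_i\text{ is not $\kappa_i$-safe}\,].
\]
The experiments $\cH_{i-1}$ and $\cH_i$ differ only in $f_i$. For fixed keys, they give the same probability to each transcript of $i$ batches in which $Q_i$ is $\kappa_i$-safe. So the joint distributions of the keys and this transcript are within statistical distance $u_i$. In particular, the advantage is at most $u_k$.

The first batch is independent of $\kappa_1$, so $u_1\le p$. For $i<k$, the set $Q_{i+1}$ is determined by $\kappa_1$ and the first $i$ batches. Hence
\[
 u_{i+1}\le u_i+\Pr_{\cH_{i-1}}[\,Q_{i+1}\text{ is not $\kappa_{i+1}$-safe}\,].
\]
In $\cH_{i-1}$, the key $\kappa_{i+1}$ affects only the table $f_{i+1}\sim\nu(\kappa_{i+1},0)$. Everything else can be simulated, so the last probability is at most $p$. Thus $u_k\le kp$.
\end{proof}

We instantiate this with Shamir's secret sharing~\cite{Sha79}.

\begin{lemma}\label{lem:base}
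Let $M$ be large and $1\le k\le M/10$. There is a $k$-step chain with $M$ cells, keys of $O(\log^2M)$ bits, and entries of $f$ of $O(k\log^2M)$ bits, such that:
\begin{enumerate}[(i)]
\item for each $(\kappa_1,f)$ in the support of $\cE_b$, an algorithm that is given $\kappa_1$ and access to any $f'$ with $\dist(f,f')\le1/100$ outputs $b$ with probability at least $0.99$, using $k$ batches and $O(k\log(2k)\log M)$ queries;
\item every $(M/100)$-attacker has advantage at most $0.1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t=\lceil\log M\rceil$ and $R=\lfloor M/(3t+1)\rfloor$. Identify at least half of the cells with $[3t+1]\times\Z_R$, and fill the remaining cells with zeros. Let $\cK=\Z_R^{3t+1}$. A key $\kappa$ partitions the identified cells into $R$ \emph{lines}
\[
 S(\kappa,z)=\{(j,z+\kappa(j)):j\in[3t+1]\},\qquad z\in\Z_R .
\]
Embed $\cK$ in a field of size $2^{t(3t+1)}$, and fix distinct nonzero field elements $\alpha_1,\dots,\alpha_{3t+1}$. To draw from $\nu(\kappa,\sigma)$, choose for each line an independent uniform polynomial of degree at most $t$ with constant term $\sigma$. Write its value at $\alpha_j$ in the $j$th cell of the line.

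For (i), a line with at most $t$ errors determines the secret. At most a $1/50$ fraction of the identified cells are corrupted, so at most a $3/50$ fraction of the lines have more than $t$ errors. Given $\kappa_i$, the algorithm reads $O(\log(2k))$ random lines in one batch. A plurality vote recovers $\kappa_{i+1}$ except with probability $1/(100k)$.

For (ii), a set that meets every line in at most $t$ cells is safe, and its entries in the identified cells are independent and uniform. To bound the probability of violating this condition, we may therefore answer queries to those cells with uniform values. The queried set is then independent of $\kappa$.

Fix this set and fix $z$. The $3t+1$ cells of $S(\kappa,z)$ belong to the set independently, and their expected number is $\mu\le M/(100R)\le3(t+1)/50$. More than $t$ of them belong to it with probability at most
\[
 \frac{\mu^{t+1}}{(t+1)!}\le\Big(\frac{3e}{50}\Big)^{t+1}\le M^{-2}.
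\]
A union bound over $z$ shows that Lemma~\ref{lem:chain} applies with $p=1/M$.
\end{proof}

\subsection{A Hierarchy from an Atlas}

The first batch of the algorithm below has two jobs: it identifies the hidden relabelling, and it learns the first key. Doing both at once is what makes the separation hold between $k$ and $k-1$ rounds.

\begin{proof}[Proof of Lemma~\ref{lem:atlas}]
Choose an even $s=\Theta(k\log^2N)$ that is large enough for Fact~\ref{fact:code} to encode the entries of $f$ in Lemma~\ref{lem:base}, for every $M\le N$. Use that lemma with $M=\lfloor N/(3s)\rfloor$, and put $\eta=10^{-6}$.

\paragraph{Markers.}
Make each $a\in[N]$ a \emph{marker} with probability $1/2$. For each marker $a$ and key $\kappa$, choose a uniform bit $p_\kappa(a)$. All choices are independent. Call two pairs $(\kappa,\mu),(\kappa',\mu')\in\cK\times\cM$ \emph{distant} if $\kappa\ne\kappa'$ or $\dist(\mu,\mu')\ge\eta$.

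For two distant pairs, consider the fraction of $z\in D$ for which $\mu(z)$ and $\mu'(z)$ are both markers and $p_\kappa(\mu(z))\ne p_{\kappa'}(\mu'(z))$. Its expectation is at least $\eta/8$. The choices made at a single $a\in[N]$ change it by at most $2/N$. By McDiarmid's inequality, it is at least $\eta/16$ except with probability $\exp(-\eta^2N/512)$.

If $c$ is small enough, a union bound lets us fix the choices so that this holds for all distant pairs. By Hoeffding's inequality, we may also assume that at least $N/3$ positions are not markers, and that each $p_\kappa$ has a $1/2\pm o(1)$ fraction of ones.

\paragraph{The distributions.}
Draw $(\kappa_1,f)\sim\cE_b$ and define $u\in\{0,1\}^N$ as follows. On the markers, $u$ equals $p_{\kappa_1}$. In $M$ fixed disjoint blocks of $s$ non-markers, it contains the encodings of the entries of $f$. The remaining positions hold a fixed, nearly balanced string. Let $\cD_b$ be the distribution of $x=u\circ\lambda$.

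For each $z$, the point $\varphi(z)$ is uniform in $\Omega$. So by the definition of an atlas, the label of a uniform point is within statistical distance $1/N$ of uniform. Hence $\wt(x)=1/2\pm o(1)$.

A query to $x$ can be answered from $\kappa_1$ and at most one cell of $f$, and which cell is needed does not depend on $\kappa_1$. By Lemma~\ref{lem:base}(ii), every $(k-1)$-adaptive algorithm with at most $M/100$ queries has advantage at most $0.1$.

\paragraph{The algorithm.}
On input $y$, draw $\varphi$ and work with $y'=y\circ\varphi$. This makes the algorithm $G$-invariant. Suppose that $\dist(x,y)\le\delta$, and put $\mu=\lambda\circ\varphi$. With probability at least $0.98$, we have $\mu\in\cM$ and $\dist(y',u\circ\mu)\le100\delta=\eta/100$. Assume that this is so.

The \emph{conflict} of $(\kappa',\mu')$ is the fraction of $z$ for which $\mu'(z)$ is a marker and $p_{\kappa'}(\mu'(z))\ne y'(z)$. The true pair $(\kappa_1,\mu)$ has conflict at most $\eta/100$. Every pair distant from it has conflict at least $\eta/16-\eta/100$.

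The first batch reads $y'$ at $O(\rho+\log^2N)$ uniform points. With probability at least $0.99$, this estimates all conflicts to within $\eta/100$. The pair $(\kappa',\mu')$ with the smallest estimate then has $\kappa'=\kappa_1$ and $\dist(\mu,\mu')<\eta$.

For each $a\in[N]$, choose a uniform $z_a\in\mu'^{-1}(a)$ and put $u'(a)=y'(z_a)$. Then $\E\dist(u,u')\le2\eta$, so $\dist(u,u')\le200\eta$ with probability at least $0.99$. Let $f'$ be obtained by decoding each block of $u'$ to the nearest codeword. A wrongly decoded block has at least $s/8$ errors, and $N/s\le4M$. Therefore $\dist(f,f')\le6400\eta<1/100$.

The algorithm now applies Lemma~\ref{lem:base}(i) to $f'$, reading $s$ bits for each cell that it needs. In total it uses $k+1$ batches and $O(\rho+k^2\log(2k)\log^3N)$ queries, and it outputs $b$ with probability at least $0.95$. Every $x$ in the support of $\cD_b$ is thus $b$-good, and Lemma~\ref{lem:transfer} completes the proof.
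\end{proof}

\subsection{A Hierarchy from a Deep Tree}

In a deep tree, a key will be a \emph{depth}, and the secret is revealed by pairs of leaves that branch at exactly that depth.

\begin{proof}[Proof of Lemma~\ref{lem:deep}]
Let $\Lambda=\Z_N\times(\{0,1\}\times\Z_N)^k$, and let $s=O_k(\log N)$ be as in Fact~\ref{fact:code}. Take $L=N+s+1$, and take $m$ sufficiently large in terms of $k$ and $N$. The nodes of depth $N$ are the cells. We use the alphabet $\{\pm1\}$, with $\star=1$.

\paragraph{Storing a symbol below a cell.}
In this step, depths are measured from the cell, and norms are $L^2$ norms for the uniform measure on the leaves below it. For a function $y$ on these leaves, let $y_j(\omega)$ be the average of $y$ below the depth-$j$ ancestor of $\omega$. Define
\[
 e(y)=\big(\|y_{j+1}-y_j\|\big)_{j\in[s]}\in\mathbb R^s .
\]
The maps $y\mapsto y_{j+1}-y_j$ are orthogonal projections onto mutually orthogonal subspaces. Hence $\|e(y)-e(x)\|_2\le\|y-x\|=2\sqrt{\dist(x,y)}$ for $\pm1$-valued $x$ and $y$.

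For $\sigma\in\Lambda$, let $I_\sigma\subseteq[s]$ be the support of its codeword, and let $e_\sigma=\sqrt{2/s}\,\mathbf 1_{I_\sigma}$. These vectors are at mutual distance at least $1/\sqrt2$. To store $\sigma$, assign the children of the cell to the elements of $I_\sigma$ as evenly as possible. In the subtree of a child assigned to $j$, each node of depth $j$ splits its children as evenly as possible between $+1$ and $-1$, and the leaves inherit these signs. As $m\to\infty$, the resulting function $x$ has mean tending to $0$ and $e(x)\to e_\sigma$. So we may assume that $\|e(x)-e_\sigma\|_2\le0.1$.

To read the cell, note that $e(y)_j^2=\|y_{j+1}\|^2-\|y_j\|^2$. Moreover, $\|y_j\|^2=\E[y(\omega)y(\omega')]$, where $\omega$ and $\omega'$ are independent uniform leaves below a uniform node of depth $j$. With $O(s^3\log s)$ non-adaptive queries, we can estimate all of $\|y_1\|^2,\dots,\|y_{s+1}\|^2$ to within $1/(200s)$, except with probability $1/1000$. Since $|\alpha-\beta|^2\le|\alpha^2-\beta^2|$ for $\alpha,\beta\ge0$, this gives $e(y)$ to within $0.1$.

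If $\dist(x,y)\le1/400$ below the cell, then our estimate is within $0.3<1/(2\sqrt2)$ of $e_\sigma$, and we recover $\sigma$. Consequently, if the whole input is corrupted in at most a $\delta$ fraction of its positions, then a uniformly random cell is misread with probability at most $1/500$.

\paragraph{The scheme.}
Depths are now measured from the root. Let $\cK=\Z_N=\{0,\dots,N-1\}$. To draw from $\nu(\kappa,\sigma)$, give each node $v$ of depth $\kappa$ a uniform mask $r_v\in\Z_N$, and give each child $z$ of $v$ a uniform bit $\beta_z$, all independently. Every cell at or below $z$ receives the entry $(\beta_z,r_v+\beta_z\sigma)$.

To draw from $\cD_b$, draw $(\kappa_1,f)$ from the $k$-step chain $\cE_b$. Below each cell, store the symbol consisting of $\kappa_1$ and that cell's entry in $f$. For large $m$, the weight of the resulting string is within $\eps_0$ of $1/2$.

\paragraph{The algorithm.}
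The first batch reads $\kappa_1$ from a uniform cell. Given $\kappa_i$, a \emph{trial} picks a uniform node of depth $\kappa_i$ and reads two independent uniform cells below it. If their bits in $f_i$ differ, then the difference of their second coordinates is a vote for $\kappa_{i+1}$.

For large $m$, with probability at least $0.9$ over the instance, the true bits differ with probability at least $0.4$ in a trial, for every $i$. Fix such an instance and any input within distance $\delta$ of it. A trial casts the right vote with probability at least $0.39$, and a wrong vote with probability at most $0.004$. So one batch of $O(\log(2k))$ trials finds $\kappa_{i+1}$ except with probability $1/(100k)$.

The algorithm uses $k+1$ batches and $O_k(\log^4N)$ queries, and it is invariant under all automorphisms of the tree. Thus $x\sim\cD_b$ is $b$-good with probability at least $0.9$.

\paragraph{The lower bound.}
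Say that a set of cells \emph{branches} at depth $\kappa$ if two of its members have their lowest common ancestor at that depth. A set of at most $Q$ cells branches at fewer than $Q$ depths. If a set does not branch at $\kappa$, then it is $\kappa$-safe. Indeed, its cells fall into classes according to their depth-$\kappa$ ancestors, and each class has a single entry, which is uniform and independent of the others.

To bound the probability of branching at $\kappa$, we may therefore answer the $j$th class encountered by $\xi_j$, where $\xi_1,\xi_2,\dots$ are independent and uniform. Fix these values and the coins of the algorithm. The answers now depend on $\kappa$ only through the partition of the queried cells into classes.

As $\kappa$ varies, the partitions of a fixed set of at most $Q$ cells are nested, so there are at most $Q$ of them. After $k$ batches, there are thus at most $Q^{k-1}$ possibilities for the queried set. Hence at most $Q^k$ values of $\kappa$ lead to branching at $\kappa$.

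For $Q\le N^{1/(2k)}$, Lemma~\ref{lem:chain} bounds the advantage by $k/\sqrt N\le0.1$. A query to $x$ is answered from $\kappa_1$ and one cell of $f$, so Lemma~\ref{lem:transfer} completes the proof.
\end{proof}

\subsection{The Exponent Is Optimal}

In a tree with $d$ large levels we can set up $h^d$ addresses, each of which can be reached adaptively with $O(h)$ queries.

\begin{proof}[Proof of Lemma~\ref{lem:exp}]
Constants may depend on $d$, $B$ and $k$, except that $C$ and $\delta$ below do not depend on $k$. For each node on a large level, color its children with $[h]$ so that each color is used on at least a $1/(2h)$ fraction of them. The \emph{address} of a leaf is the sequence of the $d$ colors on its path from the root.

Apply Lemma~\ref{lem:base} with $k+1$ steps and with the $M=h^d$ addresses as cells. To draw from $\cD_b$, draw $(\kappa_1,f)\sim\cE_b$. Let $x(\omega)$ consist of $\kappa_1$ and the list of pairs $(a,f(a))$, where $a$ runs over the addresses of the leaves in $\pi^{-1}(\omega)$. The alphabet consists of all keys paired with lists of at most $B$ address--entry pairs, and of one extra symbol $\star$ that lists nothing. We take $w=0$.

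A query to $x$ needs $\kappa_1$ and at most $B$ cells of $f$. So every $k$-adaptive algorithm with at most $h^d/(100B)$ queries has advantage at most $0.1$.

\paragraph{Finding an address.}
Let $C\geq1$ be an integer with $de^{-C/2}\le10^{-5}$. The procedure $\textsc{Find}(a)$ moves a multiset of \emph{active} nodes down the tree, starting from the root.
\begin{itemize}
\item On a small level, each active node is replaced by a uniform child.
\item On the $j$th large level, each active node draws $Ch$ independent uniform children. For each drawn child $z$, the procedure picks a uniform leaf $\ell$ at or below $z$ and queries $\pi(\ell)$. The child becomes active if the answer lists an address whose $j$th coordinate is $a_j$.
\end{itemize}
The output is the first entry that is found listed with address $a$, or a default value if there is none. The procedure is $G$-invariant, since it uses only uniform choices in the tree.

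On the input $x$, a listed entry is never wrong. An active node whose colors so far agree with $a$ draws a child of color $a_j$ except with probability $e^{-C/2}$, and such a child becomes active. So the procedure fails on $x$ with probability at most $10^{-5}$.

Now let $y$ be any input with $\dist(x,y)\le\delta$, and let $a$ be uniform. The queries on the $j$th large level, and their answers, are independent of $a_j$. So each drawn child becomes active with conditional probability at most $B/h$, whatever $y$ is. By induction, after $j$ large levels, the expected multiplicity of any node is at most $(CB)^j$ divided by the number of nodes of its depth. It follows that on the $j$th large level each point of $\Omega$ is queried at most $(CB)^{j-1}Ch/n$ times in expectation. In particular, the expected total number of queries is at most $d(CB)^dh$.

Run the procedure on $x$ and on $y$ with the same address and coins. The outputs agree unless, on the $j$th large level for some $j$, the run on $y$ queries a point $\omega$ with $x(\omega)\ne y(\omega)$ such that $x(\omega)$ or $y(\omega)$ lists an address with $j$th coordinate $a_j$. This has probability at most
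\[
 \sum_{j=1}^d(CB)^{j-1}Ch\cdot\delta\cdot\frac{2B}{h}\le2d(CB)^d\delta .
\]
Choose $\delta$ so that this is $10^{-5}$, and stop the procedure after $10^5d(CB)^dh$ queries. For uniform $a$, it then returns $f(a)$ except with probability $3\cdot10^{-5}$.

\paragraph{The algorithm.}
Define $f'(a)$ by an independent run of $\textsc{Find}(a)$ for each $a$. By Markov's inequality, $\dist(f,f')\le1/100$ with probability at least $0.99$. The algorithm reads $\kappa_1$ from a uniform point and applies Lemma~\ref{lem:base}(i) to $f'$, calling $\textsc{Find}$ only when needed. It makes $O(h\log h)$ queries and outputs $b$ with probability at least $0.9$. Lemma~\ref{lem:transfer} gives the result, with $\eps_1=\delta/2000$.
\end{proof}

\section{Some Concluding Remarks}\label{sec:misc}

\subsection{On Computing the Dimension}

Lemmas~\ref{lem:sim}, \ref{lem:univ} and~\ref{lem:exp} show that the dimension can be read off from any family of $(d,B)$-trees in which all $d$ large levels grow together without bound. For $d$-uniform hypergraphs, take the tree of ordered tuples of at most $d$ distinct vertices, and let $\pi$ forget the order. The dimension is $d$. For square matrices up to row and column permutations, choose a row and then a column. The dimension is $2$. The $d$-fold iterated wreath products of the groups $S_m$ have dimension $d$.

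In contrast, cyclic groups, affine groups over a fixed finite field, and the groups that permute and negate the variables of a Boolean function are not tame. All of them satisfy $\log|G|=O(\log^2n)$. For constant $k$, Theorem~\ref{thm:small} gives each of them a separation of $O(\log^3n)$ versus $\Omega(n/\log^2n)$.

\subsection{On What the Collapse Preserves}

The simulation in Lemma~\ref{lem:sim} reproduces exactly the output distribution of the original algorithm on a random translate of the input. It therefore applies, with the same $O(q^d)$ bound, to tolerant testing, to distance estimation, and to any other invariant promise problem. Its queries depend only on $G$ and $q$, and not on the property. So in a tame class one sampling procedure serves all invariant properties, and in the worst case it is optimal up to logarithmic factors among procedures with a constant number of rounds.

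\begin{thebibliography}{CFGMS22}

\bibitem[AFKS00]{AFKS00} N.~Alon, E.~Fischer, M.~Krivelevich and M.~Szegedy. Efficient testing of large graphs. \emph{Combinatorica} 20, 2000.

\bibitem[BCG+20]{BCG20} S.~Ben-David, A.~M. Childs, A.~Gily\'en, W.~Kretschmer, S.~Podder and D.~Wang. Symmetries, graph properties, and quantum speedups. In \emph{FOCS}, 2020. arXiv:2006.12760.

\bibitem[BHR05]{BHR05} E.~Ben-Sasson, P.~Harsha and S.~Raskhodnikova. Some 3CNF properties are hard to test. \emph{SIAM J. Comput.} 35, 2005.

\bibitem[CFGMS22]{CFGMS22} S.~Chakraborty, E.~Fischer, A.~Ghosh, G.~Mishra and S.~Sen. Testing of index-invariant properties in the huge object model. arXiv:2207.12514, 2022.

\bibitem[CG17]{CG17} C.~L. Canonne and T.~Gur. An adaptivity hierarchy theorem for property testing. In \emph{CCC}, 2017. ECCC TR17-029.

\bibitem[CH03]{CH03} G.~Cherlin and E.~Hrushovski. \emph{Finite Structures with Few Types}. Annals of Mathematics Studies 152, Princeton University Press, 2003.

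\bibitem[CHL85]{CHL85} G.~Cherlin, L.~Harrington and A.~H. Lachlan. $\aleph_0$-categorical, $\aleph_0$-stable structures. \emph{Ann. Pure Appl. Logic} 28, 1985.

\bibitem[FR26]{FR26} Y.~Fei and R.~Rubinfeld. Testing bipartiteness in logarithmic rounds. arXiv:2606.13583, 2026.

\bibitem[GR11]{GR11} O.~Goldreich and D.~Ron. Algorithmic aspects of property testing in the dense graphs model. \emph{SIAM J. Comput.} 40, 2011.

\bibitem[GT03]{GT03} O.~Goldreich and L.~Trevisan. Three theorems regarding testing graph properties. \emph{Random Structures \& Algorithms} 23, 2003.

\bibitem[GW21]{GW21} O.~Goldreich and A.~Wigderson. Non-adaptive vs adaptive queries in the dense graph testing model. In \emph{FOCS}, 2021. ECCC TR20-160.

\bibitem[Mar02]{Mar02} A.~Mar\'oti. On the orders of primitive groups. \emph{J. Algebra} 258, 2002.

\bibitem[NW93]{NW93} N.~Nisan and A.~Wigderson. Rounds in communication complexity revisited. \emph{SIAM J. Comput.} 22, 1993.

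\bibitem[PS82]{PS82} C.~H. Papadimitriou and M.~Sipser. Communication complexity. In \emph{STOC}, 1982.

\bibitem[RS06]{RS06} S.~Raskhodnikova and A.~Smith. A note on adaptivity in testing properties of bounded degree graphs. ECCC TR06-089, 2006.

\bibitem[Sco80]{Sco80} L.~L. Scott. Representations in characteristic $p$. In \emph{The Santa Cruz Conference on Finite Groups}, Proc. Sympos. Pure Math. 37, 1980.

\bibitem[Sha79]{Sha79} A.~Shamir. How to share a secret. \emph{Comm. ACM} 22, 1979.

\bibitem[Sud10]{Sud10} M.~Sudan. Invariance in property testing. ECCC TR10-051, 2010.

\end{thebibliography}

\end{document}
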